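\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathscr O}
\newcommand{\cM}{\mathscr M}
\newcommand{\cQ}{\mathscr Q}
\newcommand{\cZ}{\mathscr Z}
\newcommand{\cB}{\mathscr B}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\adj}{adj}

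\title{Zariski density of Hasse failures among quartic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over every number field, the smooth quartic surfaces of geometric Picard rank one that fail the Hasse principle are Zariski dense among all quartic surfaces.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In 1962 Swinnerton-Dyer \cite{SD1} found a smooth cubic surface that has points over every completion of $\Q$ and no rational point. Examples of this kind come from equations of a special shape, and one may ask whether they all lie in a proper closed subset of the moduli space. Elsenhans--Jahnel \cite{EJ} proved that for cubic surfaces they do not.

In the next degree one meets K3 surfaces. A very general quartic surface has geometric Picard group $\Z$, and on such a surface the algebraic Brauer classes used for cubic surfaces give no obstruction. We settle the question for quartic surfaces by means of a transcendental class. Let $\PP^{34}$ be the space of quartic surfaces in $\PP^3$.

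\begin{theorem}\label{thm:main}
Let $k$ be a number field. The smooth quartic surfaces $X\subset\PP^3_k$ with the following properties are Zariski dense in $\PP^{34}$:
\begin{enumerate}[\rm(i)]
\item $X(k_v)\neq\emptyset$ for every place $v$ of $k$;
\item $X(k)=\emptyset$, because of the Brauer--Manin obstruction given by a transcendental class of order $2$;
\item $X$ has geometric Picard rank one.
\end{enumerate}
If $k$ has a real place, one can also require that $X$ has no point over any extension of $k$ of odd degree.
\end{theorem}

Let $\cM=\A^{40}$ be the space of symmetric $4\times4$ matrices $M(x)$ whose entries are linear forms in $x=(x_1,\ldots,x_4)$, and let $\cQ=\A^{10}$ be the space of quadratic forms $Q(x)$. Our surfaces are
\begin{equation}\label{eq:X}
X_{M,Q}\colon\qquad \det M(x)=Q(x)^2 .
\end{equation}
We shall see that a general quartic surface can be written in this way over $\bar k$.

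\begin{remark}[The Brauer class]
We regard $M(x)$ as a quadratic form in variables $y_1,\ldots,y_4$. On $X_{M,Q}$ its determinant is a square, so it is similar to the norm form of a quaternion algebra. When $X_{M,Q}$ is smooth this gives a class $\alpha\in\Br(X_{M,Q})[2]$; see Lemma \ref{lem:brauer}. It is the restriction of the class that Artin--Mumford \cite{AM} discovered on the double solid $w^2=\det M(x)$.
\end{remark}

\begin{remark}[Literature comparison]
Zariski density of Hasse failures was proved for cubic surfaces in \cite{EJ} and for del Pezzo surfaces of degree four by Jahnel--Schindler \cite{JS}. Diagonal quartic surfaces can fail the Hasse principle, by work of Swinnerton-Dyer \cite{SD2} and Bright \cite{Br}, but they have geometric Picard rank $20$ and occupy one point of the moduli space. Other special K3 surfaces are treated by Coray--Manoil \cite{CM} and Corn--Nakahara \cite{CN}.

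The closest work is that of Hassett--V\'arilly-Alvarado \cite{HVA}. With the help of a computer they found a K3 surface over $\Q$ of degree $2$ and geometric Picard rank one that fails the Hasse principle. We borrow their plan of using a quaternion class attached to a symmetric matrix that is non-trivial at exactly one place. Berg--V\'arilly-Alvarado \cite{BVA} gave an example of degree $2$ with a class of order $3$. Quartic surfaces over $\Q$ of geometric Picard rank one are Zariski dense by van Luijk \cite{vL}; see also Terasoma \cite{Te} and Auel--Scheible \cite{AS}. To our knowledge, none of them was known to fail the Hasse principle, and Hasse failures were not known to be Zariski dense in the moduli space of polarised K3 surfaces of any degree.
\end{remark}

\subsection{Intermezzo}
The obstructed surfaces can be counted. For $M\in\cM(\Z)$ let $N_M(B)$ be the number of $Q\in\cQ(\Z)$ with coefficients in $[-B,B]$ such that $X_{M,Q}$ is smooth, has points everywhere locally, and has no adelic point orthogonal to $\alpha$.

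\begin{theorem}\label{thm:count}
There is a Zariski dense set of $M\in\cM(\Z)$ for which, as $B\to\infty$,
\[
N_M(B)\asymp_M \frac{B^{10}}{\sqrt{\log B}} .
\]
\end{theorem}

\begin{remark}[The logarithm]
This is the order of magnitude that occurs in Serre's problem on the vanishing of Brauer symbols \cite{Se1}. In particular, the obstructed surfaces have density zero in the family. The loss is caused by certain primes at which the surface acquires a node and $\alpha$ takes both values. At these primes the model \eqref{eq:X} is not regular, so the constancy theorem of \cite[\S4]{HVA} does not apply.
\end{remark}

\subsection{Reprise}
By Hilbert reciprocity, a quaternary form over $k$ of non-zero square determinant is anisotropic at an even number of places. We therefore want $M(x)$ to be anisotropic at all local points of $X_{M,Q}$ at one place $v_0$, and isotropic at all local points elsewhere. At an odd prime, isotropy can fail only if $M(x)$ has rank at most $2$ modulo that prime. For a general $M$ the rank drops to $2$ at exactly ten points, which form a closed point $z$ with residue field $K$. The argument has three steps.
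\begin{enumerate}
\item We choose $M$ by the geometric sieve, so that it has the right shape at the small places and avoids the degenerations of codimension two at all other primes.
\item For this $M$, the remaining condition on $Q$ is that one quadratic symbol is trivial at each prime of $K$ dividing $Q(z)$.
\item The ten coefficients of $Q$ match the ten points, so $Q(z)$ can be any element of $K$. We choose it by Hecke's equidistribution theorem. The symbol at the last prime factor is then forced by reciprocity. This device goes back to Hasse; see \cite{CTS}.
\end{enumerate}

\subsection{Prescribing the place of obstruction}
We shall deduce Theorem \ref{thm:main} from a more precise statement. Thin sets are meant in the sense of \cite[\S9.1]{Se2}.

\begin{theorem}\label{thm:general}
Let $k$ be a number field and let $v_0$ be a place of $k$ that is not complex. Consider the pairs $(M,Q)\in\cM(k)\times\cQ(k)$ such that $X=X_{M,Q}$ is smooth and
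\begin{itemize}
\item $X(k_v)\neq\emptyset$ for all places $v$;
\item $\alpha(x)\neq0$ for all $x\in X(k_{v_0})$;
\item $\alpha(x)=0$ for all $v\neq v_0$, all finite extensions $L/k_v$ and all $x\in X(L)$.
\end{itemize}
The set of these pairs is not thin in $k^{50}$.
\end{theorem}

\section{Symmetroids}\label{s:sym}

All fields in this section have characteristic different from $2$. We call a quadratic form \emph{soluble} if it has a non-singular zero over its field of definition. Equivalently, it contains a hyperbolic plane. We use three standard facts.
\begin{itemize}
\item Over a finite field, every form of rank at least $3$ is soluble.
\item Over a local field of odd residue characteristic, an integral form with soluble reduction is soluble.
\item If a symmetric matrix $(m_{ij})$ has rank $2$, then some $m_{ij}^2-m_{ii}m_{jj}$ is non-zero. The non-zero ones lie in a single square class, and the form is soluble exactly when this class is trivial.
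\end{itemize}

Let $Z_M\subset\PP^3$ be the scheme defined by the $3\times3$ minors of $M$, and let $\cZ\subset\cM\times\PP^3$ be the universal such scheme. Let $\Sigma_M$ be the scheme defined by the partial derivatives of $\det M$. These derivatives are linear combinations of the minors, so $Z_M\subset\Sigma_M$. It follows that
\begin{equation}\label{eq:sing}
x\in Z_M\cap X_{M,Q}\quad\Longrightarrow\quad Q(x)=0\ \text{ and }\ x\text{ is a singular point of }X_{M,Q}.
\end{equation}

Our test objects are Sylvester's symmetroids. Put $x_5=-(x_1+\cdots+x_4)$, and for $b=(b_1,\ldots,b_4)$ put
\[
M_b(x)=\sum_{i=1}^5x_iy_i^2,\qquad\text{where } y_5=-(b_1y_1+\cdots+b_4y_4).
\]
In the coordinates $x_1,\ldots,x_5$, the form $M_b$ equals $y_i^2-y_j^2$ at the point $e_i-e_j$. So these ten points lie on $Z_{M_b}$. We write $\mathbf 1=(1,1,1,1)$. The next lemma is classical; we include a proof because we need it over $\Z[1/2]$.

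\begin{lemma}\label{lem:generic}
There is an open subscheme $\cM^\circ\subset\cM_{\Z[1/2]}$, with $M_{\mathbf 1}\in\cM^\circ(\Q)$, over which $\cZ$ is finite \'etale of degree $10$, and such that every point $M$ of $\cM^\circ$ over a field has the following properties:
\begin{enumerate}[\rm(i)]
\item $M(x)$ has rank exactly $2$ at each point of $Z_M$;
\item $Z_M=\Sigma_M$ as schemes;
\item no non-zero quadratic form vanishes on $Z_M$.
\end{enumerate}
\end{lemma}

\begin{proof}
First take $M=M_{\mathbf 1}$ over $\overline\Q$. Then $\det M$ is the fourth elementary symmetric function of $x_1,\ldots,x_5$. At a singular point with no zero coordinate, all $x_i^2$ would be equal, which contradicts $\sum x_i=0$. If one coordinate vanishes on the surface, then so does a second, say $x_1=x_2=0$. The gradient is then $x_3x_4x_5\,(1,1,0,0,0)$, so the point is singular only if a third coordinate vanishes.

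Hence the singular points are the $e_i-e_j$. They are ordinary double points: at $e_4-e_5$ the tangent cone is $x_1x_2+x_1x_3+x_2x_3=0$. So $\Sigma_M$ consists of ten reduced points, and (i) and (ii) follow. In the coordinates $x_1,\ldots,x_4$ these points are the $e_i$ and the $e_i-e_j$, which gives (iii).

Near a point of rank exactly $2$, the scheme $\cZ$ is cut out in $\cM\times\PP^3$ by the three entries of a Schur complement. By the Jacobian criterion, $\cZ\to\cM$ is \'etale at all points above $M_{\mathbf 1}$. By properness, on a neighbourhood of $M_{\mathbf 1}$ it is finite \'etale of degree $10$, property (i) holds, and $\Sigma_M$ is finite. On a smaller neighbourhood $\Sigma_M$ has length at most $10$ by upper semicontinuity, which gives (ii). Finally, (iii) says that a map between two vector bundles of rank $10$ is invertible, and this is an open condition.
\end{proof}

\begin{lemma}\label{lem:dominant}
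The map $(M,Q)\mapsto\det M-Q^2$ from $\A^{50}_\Q$ to the space of quartic forms is dominant.
\end{lemma}

\begin{proof}
We show that the differential is surjective at $(M_{\mathbf 1},Q)$, for any $Q$ that vanishes at none of the ten points. Its image is $I_4+Q\cdot\cQ$, where $I_4$ is the part of degree $4$ of the ideal $I$ generated by the entries of $\adj M_{\mathbf 1}$. The Cauchy--Binet formula gives
\[
\adj M_{\mathbf 1}(x)=\sum_{i<j<l}x_ix_jx_l\;u_{ijl}u_{ijl}^{t},
\]
where $u_{ijl}$ spans the line $y_i=y_j=y_l=0$. Up to sign, these ten vectors are the $e_r$ and the $e_r-e_s$ in the coordinates $y_1,\ldots,y_4$. The matrices $u_{ijl}u_{ijl}^t$ are therefore linearly independent, and $I$ is generated by the ten monomials $x_ix_jx_l$.

Multiplying the relation $\sum x_i=0$ by $x_i^2x_j$ and by $x_i^3$ gives
\[
x_i^3x_j\equiv-x_i^2x_j^2 \pmod I,\qquad x_i^4=-\sum_{j\neq i}x_i^3x_j .
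\]
So the ten monomials $x_i^2x_j^2$ span the quartic forms modulo $I_4$, and $\dim I_4\geq25$. The elements of $I_4$ vanish at the ten points, while by Lemma \ref{lem:generic}(iii) no non-zero element of $Q\cdot\cQ$ does. Hence $I_4+Q\cdot\cQ$ has dimension $35$.
\end{proof}

The following lemma makes local solubility automatic at almost all primes, whatever $Q$ is.

\begin{lemma}\label{lem:points}
There is an absolute constant $C$ with the following property. If $\F$ is a finite field with $\#\F>C$, and if $M\in\cM^\circ(\F)$ and $Q\in\cQ(\F)$, then $X_{M,Q}$ has a smooth $\F$-point.
\end{lemma}

\begin{proof}
Suppose that $\det M-Q^2=Q_1Q_2$ for quadratic forms $Q_1,Q_2$ over $\overline\F$, possibly zero. The partial derivatives of $\det M$ then lie in the ideal $(Q,Q_1,Q_2)$. Hence the scheme $Q=Q_1=Q_2=0$ is a closed subscheme of $\Sigma_M=Z_M$, so it is finite and reduced. It follows that $Q,Q_1,Q_2$ are linearly independent and, by B\'ezout's theorem, vanish at eight of the ten points. By Lemma \ref{lem:generic}(iii), the quadratic forms vanishing at eight of these points form a space of dimension $2$. This is a contradiction.

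Over $\overline\F$ the form $\det M-Q^2$ is therefore irreducible, or else the product of a linear form and an irreducible cubic. In both cases it is square-free and has an absolutely irreducible factor defined over $\F$. The Lang--Weil estimate finishes the proof.
\end{proof}

\begin{lemma}\label{lem:brauer}
Suppose that $X=X_{M,Q}$ is a smooth quartic surface over a field $k$ of characteristic zero. There is a class $\alpha\in\Br(X)[2]$ such that, for every field $L\supset k$ and every $x\in X(L)$, one has $\alpha(x)=0$ if and only if $M(x)$ is soluble over $L$.
\end{lemma}

\begin{proof}
By \eqref{eq:sing} the rank of $M$ is at least $3$ everywhere on $X$. The symmetric matrices of rank at most $2$ have codimension $3$, so $Z_M\neq\emptyset$. Thus $Q\neq0$, and $\det M$ is a non-zero square at the generic point of $X$.

If $\langle a,b,c\rangle$ is a non-degenerate subform of a quaternary form of non-zero square determinant, then the quaternary form is $\langle a,b,c,abc\rangle$. This is similar to the norm form of $(-ab,-ac)$, the even Clifford algebra of $\langle a,b,c\rangle$. A quaternion algebra is determined by the similarity class of its norm form, so this algebra does not depend on the subform. Applied at the generic point, this defines $\alpha\in\Br(k(X))[2]$.

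Each point of $X$ has a neighbourhood on which the restriction of $M$ to some fixed three-dimensional subspace is non-degenerate. The even Clifford algebra of this restriction is an Azumaya algebra representing $\alpha$. So $\alpha$ is unramified, and $\alpha\in\Br(X)$. Moreover, $\alpha(x)=0$ exactly when a non-degenerate ternary subform of $M(x)$ is isotropic. If $M(x)$ has rank $3$, this is the same as solubility. It is also the same if $M(x)$ has rank $4$, because an isotropic quaternary form of square determinant is hyperbolic.
\end{proof}

\section{Geometric sieve}\label{s:sieve}

From now on $k$ is a number field of degree $n$, and $v_0$ is a fixed place that is not complex. For a finite place $v$ we write $\cO_v$ for the ring of integers of $k_v$ and $\F_v$ for the residue field. For a vector $a$ over $k$, we let $\|a\|$ be the largest modulus of a complex conjugate of one of its coordinates. We shall use the theorem of Cohen and Serre \cite[\S13.1]{Se2}: if $T\subset k^m$ is thin, then
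\begin{equation}\label{eq:thin}
\#\{a\in T\cap\cO_k^m:\|a\|\leq B\}\ll_T B^{(m-1/2)n}\log B .
\end{equation}
We shall also use Ekedahl's sieve \cite{Ek}, in the form given for number fields in \cite[\S3]{BBL}.

\begin{lemma}[Ekedahl]\label{lem:ekedahl}
Let $\cB\subset\A^m_{\cO_k}$ be a closed subset whose generic fibre has codimension at least $2$. Let $S_0$ be a finite set of places that contains the archimedean ones and all $v$ with $\cB(\F_v)=\F_v^m$. For $v\in S_0$ let $U_v\subset k_v^m$ be non-empty, open and stable under $k_v^*$. Consider the $a\in\cO_k^m$ that lie in $U_v$ for all $v\in S_0$ and whose reduction lies outside $\cB$ for all $v\notin S_0$. These have positive lower density when ordered by $\|a\|$.
\end{lemma}

Let $\cB\subset\cM$ be the closed set of those $M$ for which at least one of the following holds:
\begin{enumerate}[(a)]
\item $M(x)$ has rank at most $1$ at some geometric point $x\in\PP^3$;
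\item $Z_M$ has positive dimension;
\item the binary quartics $\det M(x_1,x_2,0,0)$ and $\det M(0,0,x_3,x_4)$ both have discriminant zero.
\end{enumerate}

\begin{lemma}\label{lem:codim}
The generic fibre of $\cB$ has codimension at least $2$. Moreover, after enlarging the absolute constant $C$, the following holds. If $\F$ is a finite field of odd order greater than $C$ and $M\in\cM(\F)$ lies outside $\cB$, then there is $Q\in\cQ(\F)$ that vanishes at no geometric point of $Z_M$ and for which $X_{M,Q}$ has a smooth $\F$-point.
\end{lemma}

\begin{proof}
In the space of symmetric $4\times4$ matrices, those of rank at most $1$ and at most $2$ form irreducible varieties of codimension $6$ and $3$ respectively. Hence the pairs $(M,x)$ in (a) form a variety of dimension $37$, and $\cZ_\Q$ is irreducible of dimension $40$. The map $\cZ_\Q\to\cM_\Q$ is generically finite, so the locus where it is not quasi-finite has dimension at most $39$. The image of that locus is (b), which thus has dimension at most $38$. Condition (c) is the vanishing of two non-zero polynomials in disjoint sets of variables. This proves the first claim.

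For the second claim, one of the binary quartics in (c) is separable. Hasse's bound for the corresponding curve of genus one gives $x_0\in\F^4$ with $\det M(x_0)=\delta^2\neq0$. Consider the affine space of all $Q$ with $Q(x_0)=\delta$. The condition that $x_0$ is singular on $X_{M,Q}$ defines a proper affine subspace. So does vanishing at a given geometric point of $Z_M$, because $x_0\notin Z_M$. By B\'ezout's theorem $Z_M$ has at most $27$ geometric points. If $\#\F>28$, some $Q$ avoids all these subspaces.
\end{proof}

Next we construct the sets $U_v$.

\begin{lemma}\label{lem:U}
For every place $v$ there is a non-empty open set $U_v\subset\cM(k_v)$, stable under $k_v^*$, all of whose elements $M$ have the following properties.
\begin{enumerate}[\rm(i)]
\item If $v\neq v_0$, then $M(x)$ is soluble over $L$ for every finite extension $L/k_v$ and every non-zero $x\in L^4$. Moreover, $\det M(x_0)$ is a non-zero square for some $x_0\in k_v^4$.
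\item If $v=v_0$, then $M(x_0)$ is anisotropic for some $x_0\in k_v^4$. If $v_0$ is finite, then in addition $Z_M$ consists of ten $k_v$-points, and $M$ is soluble at each of them.
\end{enumerate}
\end{lemma}

\begin{proof}
These properties are invariant under scaling, so it is enough to find a non-empty open set on which they hold.

(i) Let $M=(m_{ij})$ be within $\varepsilon$ of the form
\[
2(x_1y_1y_2+x_2y_3y_4+x_3y_1y_3+x_4y_2y_4).
\]
Let $x_r$ be a coordinate of $x$ of largest absolute value. Some off-diagonal entry satisfies $m_{ij}(x)=x_r(1+O(\varepsilon))$, and the diagonal entries are $O(\varepsilon|x_r|)$. Hence
\[
m_{ij}^2-m_{ii}m_{jj}=m_{ij}^2\,(1+O(\varepsilon^2)).
\]
For $\varepsilon$ small enough, independently of $L$ and $x$, this is a non-zero square in $L$. So $M(x)$ contains a hyperbolic plane. Also $\det M(1,1,0,0)=1+O(\varepsilon)$ is a non-zero square.

(ii) If $v_0$ is real, take the $M$ for which $M(1,0,0,0)$ is definite. Suppose that $v=v_0$ is finite. Add $y_5^2$ to a diagonal anisotropic form in $y_1,\ldots,y_4$. The resulting form in five variables is isotropic, so it has a zero with all coordinates non-zero. After rescaling the variables, we may take this zero to be $(1,\ldots,1)$. The form is then $\sum x_iy_i^2$ with $\sum x_i=0$.

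Its restriction to $y_5=0$ is anisotropic, and hence so is its restriction to every nearby hyperplane. In other words, $M_b(x)$ is anisotropic for this $x$ and all small $b$. The condition $M_b\in\cM^\circ$ is Zariski open in $b$ and holds for $b=\mathbf 1$, so it holds for some small $b$. For this $b$ the scheme $Z_{M_b}$ consists of the ten points $e_i-e_j$, at which $M_b$ is the soluble form $y_i^2-y_j^2$ of rank $2$.

All these properties persist near $M_b$. Indeed, anisotropy is an open condition. Since $\cZ$ is \'etale over $\cM^\circ$, the ten points stay rational and vary continuously, and the square class of a non-zero principal minor is locally constant.
\end{proof}

Let $S_0$ consist of $v_0$, the archimedean places, the places above $2$, and the finitely many $v$ for which $\#\F_v\leq C$ or $\cB(\F_v)=\cM(\F_v)$.

\begin{definition}\label{def:adm}
A matrix $M\in\cM(\cO_k)$ is \emph{admissible} if
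\begin{enumerate}[(A1)]
\item $M\in U_v$ for all $v\in S_0$;
\item the reduction of $M$ lies outside $\cB$ for all $v\notin S_0$;
\item $M\in\cM^\circ(k)$, the scheme $Z_M$ is a single closed point $z$, and $M(z)$ is not soluble over the residue field of $z$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:adm}
The set of admissible matrices is not thin in $\cM(k)$.
\end{proposition}

\begin{proof}
By Lemmas \ref{lem:ekedahl}--\ref{lem:U}, the matrices satisfying (A1) and (A2) have positive lower density. By \eqref{eq:thin} they do not form a thin set. It remains to see that (A3) holds outside a thin set.

Consider the quadruples $(M,[x],[\ell_1],[\ell_2])$, where $\ell_1,\ell_2$ are non-zero linear forms in $y$ and $M(x)$ is a multiple of $\ell_1\ell_2$. They form a vector bundle over $(\PP^3)^3$, and hence an irreducible variety. The fibre of this variety over $M\in\cM^\circ(k)$ has twenty geometric points: the points of $Z_M$, each with an ordering of the two linear factors. By Hilbert's irreducibility theorem, the Galois group permutes these points transitively for $M$ outside a thin set. This gives (A3).
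\end{proof}

\section{Hilbert symbols}\label{s:hilbert}

Fix an admissible $M$. Implied constants may depend on $k$ and $M$. Write $Z_M=\Spec K$, so that $[K:k]=10$, and represent the point $z$ by a vector in $K^4$. Choose $i,j$ such that
\[
\lambda=m_{ij}(z)^2-m_{ii}(z)m_{jj}(z)
\]
is non-zero. By (A3), $\lambda$ is not a square in $K$. By Lemma \ref{lem:generic}(iii), the map
\begin{equation}\label{eq:ev}
\cQ(k)\longrightarrow K,\qquad Q\longmapsto Q(z),
\end{equation}
is an isomorphism of vector spaces over $k$. It identifies $\cQ(k_v)$ with $\prod_{w\mid v}K_w$.

Choose a finite set of places $S\supset S_0$ such that the following hold for all $v\notin S$:
\begin{itemize}
\item $M\in\cM^\circ(\cO_v)$;
\item at every $w\mid v$, the vector $z$ is primitive and $\lambda$ is a unit;
\item the map \eqref{eq:ev} identifies $\cQ(\cO_v)$ with $\prod_{w\mid v}\cO_w$.
\end{itemize}
We call a prime $w$ of $K$ not above $S$ \emph{split} if $\lambda$ is a square modulo $w$, and \emph{inert} otherwise.

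\begin{definition}
A form $Q\in\cQ(k_v)$ is \emph{good at $v$} if $X_{M,Q}(k_v)\neq\emptyset$ and the following holds.
\begin{itemize}
\item If $v\neq v_0$, then $M(x)$ is soluble over $L$ for all finite $L/k_v$ and all $x\in X_{M,Q}(L)$.
\item If $v=v_0$, then $M(x)$ is anisotropic for all $x\in X_{M,Q}(k_v)$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:split}
Let $v\notin S$ and $Q\in\cQ(\cO_v)$. If every prime $w\mid v$ that divides $Q(z)$ is split, then $Q$ is good at $v$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:points} and Hensel's lemma give a $k_v$-point. Let $x\in X_{M,Q}(L)$ be represented by a primitive vector, and let $\bar x$ be its reduction. It is enough to show that $M(\bar x)$ is soluble. This holds if the rank is at least $3$, so assume that $\bar x$ lies on $Z_M$.

Over $\cO_v$ the scheme $Z_M$ is finite \'etale, so it is the disjoint union of the $\Spec\cO_w$ for $w\mid v$. Hence $\bar x$ is the image of $z$ modulo some $w$, under an embedding of $\F_w$ into the residue field of $L$. By \eqref{eq:sing} we have $Q(\bar x)=0$, so $w$ divides $Q(z)$. Thus $\lambda$ is a non-zero square in $\F_w$, and $M(\bar x)$ is soluble.
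\end{proof}

The following partial converse is needed only for the upper bound in Theorem \ref{thm:count}.

\begin{lemma}\label{lem:inert}
Let $v\notin S$ and $Q\in\cQ(\cO_v)$. Suppose that $Q(z)$ has valuation $1$ at an inert prime $w$ with $K_w=k_v$. Then $M(x)$ is soluble for some $x\in X_{M,Q}(k_v)$ and anisotropic for another.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:points} there is a point with smooth reduction. By \eqref{eq:sing} this reduction lies outside $Z_M$, so $M$ is soluble at that point.

Now view $z$ as a primitive vector in $\cO_v^4$, and let $\pi$ be a uniformiser. After an integral change of the variables $y$ we have $M(z)=D\oplus0$, where $D$ is a binary form that is anisotropic modulo $\pi$. Put $\delta=\det D$. For $e\in\cO_v^4$ let $E(e)$ be the lower right $2\times2$ block of $M(e)$. The equation $E(e)\equiv0\pmod\pi$ describes the tangent space at $\bar z$ of the reduction of $Z_M$. That scheme is \'etale, so modulo $\pi$ the kernel of $E$ is spanned by $\bar z$. Thus $E$ is surjective modulo $\pi$, and we can choose $e$ with $E(e)\equiv D\pmod\pi$.

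Put $x(t)=z+\pi te$. For every unit $t$, taking a Schur complement shows that $M(x(t))$ is equivalent to $D'\oplus\pi tD''$ with $D'\equiv D''\equiv D\pmod\pi$. This form is anisotropic.

It remains to find a unit $t$ for which $x(t)$ lies on the surface. Let $q_0=Q(z)/\pi$, which is a unit, and let $q_1=\nabla Q(z)\cdot e$. The polynomial $\pi^{-2}\big(\det M(x(t))-Q(x(t))^2\big)$ lies in $\cO_v[t]$, and modulo $\pi$ it equals
\[
\delta^2t^2-(q_0+q_1t)^2=\big((\delta-q_1)t-q_0\big)\big((\delta+q_1)t+q_0\big).
\]
At least one of $\delta\pm q_1$ is a unit, so there is a root in $\F_v^*$. This root is simple, because the two factors add up to $2\delta t$. Hensel's lemma lifts it.
\end{proof}

At the places in $S$ we must make $Q$ good and also control a Hilbert symbol.

\begin{lemma}\label{lem:V}
For each $v\in S$ there is a non-empty open set $V_v\subset\cQ(k_v)$, relatively compact in $\prod_{w\mid v}K_w^*$, with the following properties.
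\begin{enumerate}[\rm(i)]
\item If $v$ is finite, every $Q\in V_v$ is good at $v$. If $v$ is archimedean, there is $t_0>0$ such that $tQ$ is good at $v$ for all $Q\in V_v$ and all real $t\geq t_0$.
\item We have $(Q(z),\lambda)_w=1$ for all $Q\in V_v$ and all $w\mid v$.
\item If $v$ is finite and $v\neq v_0$, then $V_v\subset\cQ(\cO_v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\prod K_w^*$ is open and dense in $\cQ(k_v)$, so relative compactness can be arranged at the end by shrinking. At a complex place there is nothing else to prove. For the other $v\in S_0$, let $x_0$ be as in Lemma \ref{lem:U}. In every case $\det M(x_0)=\delta^2$ with $\delta\in k_v^*$, because an anisotropic quaternary form over $k_v$ has square determinant.

\emph{Case 1: $v\in S\setminus S_0$.} By (A2) we can choose a form over $\F_v$ as in Lemma \ref{lem:codim}. Let $V_v$ be the set of its lifts. For $Q\in V_v$, Hensel's lemma gives a $k_v$-point. By \eqref{eq:sing}, the rank of $M$ is at least $3$ on the reduction of $X_{M,Q}$, so $Q$ is good.

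For (ii), rescale $z$ so that it is primitive at $w$. This changes $Q(z)$ and $\lambda$ by squares. Now $Q(z)$ is a unit. By (A2) the reduction of $M(z)$ has rank exactly $2$, so $\lambda$ is a unit times a square. Since $w$ is odd, the symbol is trivial.

\emph{Case 2: $v\in S_0$ is finite and $v\neq v_0$.} Take $x_0$ primitive, so that $\delta\in\cO_v$. The integral forms with $Q(x_0)=\delta$ are Zariski dense among all forms with this property. So for one of them $x_0$ is a smooth point of $X_{M,Q}$. By the implicit function theorem, the surface has a $k_v$-point for all nearby $Q$. Lemma \ref{lem:U}(i) shows that these $Q$ are good. It also shows that $\lambda$ is a square in each $K_w$, which gives (ii).

\emph{Case 3: $v=v_0$ is finite.} As in Case 2, choose $Q_1$ such that $x_0$ is a smooth point of $X_{M,Q_1}$. Let $q$ be a quadratic form with radical $k_vx_0$ that is anisotropic on $k_v^4/k_vx_0$, and put $Q=Q_1+\tau q$. Then $x_0$ is a smooth point of $X_{M,Q}$ for every $\tau\in k_v$.

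The primitive vectors $x$ for which $M(x)$ is isotropic form a compact set, and $q$ does not vanish on this set. If $|\tau|$ is large, then $|Q(x)|^2>|\det M(x)|$ throughout the set. So $Q$ is good, and so is every form close to $Q$. By Lemma \ref{lem:U}(ii), $\lambda$ is a square in each $K_w$, which gives (ii).

\emph{Case 4: $v$ is real.} Let $\Omega\subset\PP^3(\R)$ be a small open neighbourhood of $x_0$ on which $\det M>0$, and on which $M$ is definite if $v=v_0$. Let $q$ be positive semi-definite with radical $\R x_0$, and let $\ell$ be a linear form with $\ell(x_0)\neq0$. For small $\varepsilon>0$ there are $c>0$ and a neighbourhood $V_v$ of $q-\varepsilon\ell^2$ such that every $Q\in V_v$ satisfies
\[
Q(x_0)\leq-c,\qquad Q(x)\geq c\ \text{ for all unit vectors }x\text{ outside }\Omega .
\]
For large $t$, the form $\det M-t^2Q^2$ is negative outside $\Omega$. It is positive at the real zeros of $Q$, which exist and lie in $\Omega$. Hence $X_{M,tQ}(\R)$ is non-empty and contained in $\Omega$. This proves (i) if $v=v_0$; otherwise we also use Lemma \ref{lem:U}(i). The real points of $Z_M$ lie outside $\Omega$, so $Q(z)>0$ at every real $w\mid v$. This gives (ii).
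\end{proof}

We need one elementary estimate. Let $h$ be a function on the primes of a number field with $0\leq h(\mathfrak p)\ll1/\Nm\mathfrak p$ and $\sum_{\Nm\mathfrak p\leq Y}h(\mathfrak p)=\frac12\log\log Y+O(1)$. Then
\begin{equation}\label{eq:half}
\sum_{\Nm\mathfrak b\leq Y}\mu^2(\mathfrak b)\prod_{\mathfrak p\mid\mathfrak b}h(\mathfrak p)\gg\sqrt{\log Y}.
\end{equation}
To see this, fix a small $\eta>0$ and give each square-free $\mathfrak b$ composed of primes of norm at most $Y^\eta$ the weight $\prod_{\mathfrak p\mid\mathfrak b}h(\mathfrak p)$. The total weight is $\gg_\eta\sqrt{\log Y}$, and the weighted mean of $\log\Nm\mathfrak b$ is $O(\eta\log Y)$. By Markov's inequality, the ideals of norm at most $Y$ carry at least half of the weight.

\begin{proposition}\label{prop:many}
There is an integer $m\geq1$, equal to $1$ if $v_0$ is real, such that for all large $B$
\[
\#\{Q\in m^{-1}\cQ(\cO_k):\|Q\|\leq B,\ Q\text{ is good at every place}\}\gg\frac{B^{10n}}{\sqrt{\log B}} .
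\]
\end{proposition}

\begin{proof}
Let $S_K$ be the set of places of $K$ above $S$. Embed $\R_{>0}$ diagonally in the archimedean components of the id\`ele group $J_K$, and consider the compact group
\[
G=J_K\Big/\Big(K^*\cdot\R_{>0}\cdot\prod_{w\notin S_K}\cO_w^*\Big).
\]
A non-zero ideal $\mathfrak a$ of $\cO_{K,S_K}$ has a class $[\mathfrak a]\in G$. It is represented by any id\`ele that equals $1$ on $S_K$ and generates $\mathfrak a$ elsewhere. Put $V=\prod_{v\in S}V_v\subset\prod_{w\in S_K}K_w^*$, and let $W$ be the image of $V^{-1}$ in $G$. Then $W$ is non-empty and open.

If $[\mathfrak a]\in W$, there are $\xi\in K^*$ and $t\in\R_{>0}$ such that
\begin{equation}\label{eq:xi}
\xi\,\cO_{K,S_K}=\mathfrak a,\qquad (\xi)_{w\in S_K}\in tV .
\end{equation}
Here $t$ acts only on the archimedean components. Since $V$ is relatively compact, the product formula gives $t^{10n}\asymp\Nm\mathfrak a$.

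By Hecke's theorem \cite[Chapter XV, \S5]{La}, the classes of prime ideals, ordered by norm, are equidistributed in $G$. By compactness there are finitely many non-empty open sets such that every translate of $W$ contains one of them. Hence, for large $y$ and uniformly in $g\in G$,
\begin{equation}\label{eq:hecke}
\#\{\mathfrak P:y/2<\Nm\mathfrak P\leq y,\ [\mathfrak P]\in gW\}\gg\frac y{\log y}.
\end{equation}

Let $Y$ be large. Consider the ideals $\mathfrak a=\mathfrak b\mathfrak P$ with $Y/2<\Nm\mathfrak a\leq Y$ and $[\mathfrak a]\in W$, where $\mathfrak P$ is prime and $\mathfrak b$ is a square-free product of split primes with $\Nm\mathfrak b\leq Y^{1/3}$. The ideal $\mathfrak a$ determines $\mathfrak P$, which is its only prime factor of norm greater than $Y^{1/3}$. Since $\lambda$ is not a square, the split primes satisfy $\sum_{\Nm\mathfrak p\leq Y}1/\Nm\mathfrak p=\frac12\log\log Y+O(1)$. By \eqref{eq:hecke} and \eqref{eq:half}, the number of these ideals $\mathfrak a$ is
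\[
\gg\frac Y{\log Y}\sum_{\mathfrak b}\frac1{\Nm\mathfrak b}\gg\frac Y{\sqrt{\log Y}} .
\]

For each of them choose $\xi$ as in \eqref{eq:xi}, and let $Q\in\cQ(k)$ be the form with $Q(z)=\xi$. Different ideals give different forms. As $t\asymp Y^{1/(10n)}$ is large, Lemma \ref{lem:V}(i) shows that $Q$ is good at every $v\in S$.

By Lemma \ref{lem:V}(ii) and the positivity of $t$, we have $(\xi,\lambda)_w=1$ for $w\in S_K$. The symbol is also trivial at the primes dividing $\mathfrak b$, where $\lambda$ is a square. At the remaining primes other than $\mathfrak P$ both entries are units and the residue characteristic is odd, so it is trivial there too. Hilbert reciprocity now gives $(\xi,\lambda)_{\mathfrak P}=1$. Since $\xi$ has valuation $1$ at $\mathfrak P$, the prime $\mathfrak P$ is split. The form $Q$ is integral outside $S$, so Lemma \ref{lem:split} shows that it is good at every $v\notin S$.

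Finally, $Q$ is integral at every finite place other than $v_0$, by Lemma \ref{lem:V}(iii). If $v_0$ is finite, then $Q$ lies in the bounded set $V_{v_0}$. This gives the common denominator $m$. We have $\|Q\|\ll Y^{1/(10n)}$, and the proposition follows on taking $Y$ to be a small constant multiple of $B^{10n}$.
\end{proof}

\section{Proof of main theorems}

\subsection{Proof of Theorem \ref{thm:general}}
By Lemma \ref{lem:dominant}, the pairs $(M,Q)$ for which $X_{M,Q}$ is a smooth quartic surface form a non-empty open set $\mathscr U\subset\A^{50}_k$. Suppose that the set in the theorem is thin. Its union $T$ with the complement of $\mathscr U(k)$ is then thin as well. So there are a non-zero polynomial $P_0(M,Q)$ and finitely many irreducible polynomials $P_i(M,Q,u)$, monic of degree at least $2$ in $u$, with this property: at each point of $T$, either $P_0$ vanishes or some $P_i$ has a root $u\in k$.

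By Hilbert's irreducibility theorem, for all $M$ outside a thin set the polynomial $P_0(M,\cdot)$ is non-zero and each $P_i(M,\cdot,\cdot)$ is irreducible. For such $M$ the slice $T_M=\{Q:(M,Q)\in T\}$ is thin in $k^{10}$. By Proposition \ref{prop:adm} we can choose such an $M$ that is admissible.

Let $Q$ be good at every place. Either $(M,Q)\notin\mathscr U(k)$ or, by Lemma \ref{lem:brauer}, the pair has all the properties in the theorem. In both cases $Q\in T_M$. Comparing Proposition \ref{prop:many} with \eqref{eq:thin} for the thin set $mT_M$, we obtain
\[
\frac{B^{10n}}{\sqrt{\log B}}\ll B^{10n-n/2}\log B
\]
for all large $B$. This is a contradiction. \qed

\subsection{Proof of Theorem \ref{thm:main}}
We first show that the points of $\mathscr U(k)$ for which the geometric Picard rank exceeds one form a thin set. The argument is that of Terasoma \cite{Te}.

The monodromy group of the family of all smooth complex quartic surfaces has finite index in the orthogonal group of the primitive cohomology lattice \cite{Be}. This lattice has signature $(2,19)$. The map $\mathscr U\to\PP^{34}$ is dominant, so the monodromy group of the family over $\mathscr U$ also has finite index. Its Zariski closure therefore contains $\mathrm{SO}_{21}$.

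Fix a prime $\ell$. By \cite[\S10.6]{Se2}, for all points of $\mathscr U(k)$ outside a thin set, the image of the Galois group of $k$ acting on $H^2_{\mathrm{prim}}(X_{\bar k},\Q_\ell(1))$ equals the image of the fundamental group of $\mathscr U$. For such a point no non-zero primitive class has a finite Galois orbit. Divisor classes have finite orbits, so the geometric Picard rank is one.

Now let $H\subset\PP^{34}$ be a proper closed subset. By Lemma \ref{lem:dominant} its preimage in $\mathscr U(k)$ is thin. Choose $v_0$ to be real if $k$ has a real place, and finite otherwise. Theorem \ref{thm:general} gives a pair outside both thin sets. The corresponding surface $X$ is not in $H$, has geometric Picard rank one, and has points everywhere locally.

At every adelic point of $X$ the local invariants of $\alpha$ add up to $1/2$. Hence $X(k)=\emptyset$, and $\alpha$ does not come from $\Br(k)$. The geometric Picard group of $X$ is $\Z$ with trivial Galois action, so every algebraic class comes from $\Br(k)$. Thus $\alpha$ is transcendental.

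Finally, suppose that $v_0$ is real and that $x\in X(k')$ for an extension $k'/k$ of odd degree. The class $\alpha(x)\in\Br(k')$ is non-trivial exactly at the real places of $k'$ above $v_0$. Their number is odd, which contradicts Hilbert reciprocity. \qed

\subsection{Proof of Theorem \ref{thm:count}}
Take $k=\Q$ and $v_0=\infty$. Let $M$ be admissible and lie in the image of the projection $\mathscr U\to\cM$. This image is a non-empty open set, so such $M$ are Zariski dense by Proposition \ref{prop:adm}. Only $O(B^9)$ integral forms with $\|Q\|\leq B$ give a singular surface. The lower bound therefore follows from Proposition \ref{prop:many} and Lemma \ref{lem:brauer}.

For the upper bound, let $p\notin S$, and let $r(p)$ be the number of inert primes $w$ of $K$ with $K_w=\Q_p$. Since $\lambda$ is not a square in $K$, we have
\[
\sum_{p\leq Y,\ p\notin S}\frac{r(p)}p=\frac12\log\log Y+O(1).
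\]
Suppose that $X_{M,Q}$ is smooth and that $Q(z)$ has valuation $1$ at one of these primes $w$. By Lemmas \ref{lem:brauer} and \ref{lem:inert}, the class $\alpha$ takes both values on $X_{M,Q}(\Q_p)$. So $Q$ is not counted by $N_M(B)$.

The map \eqref{eq:ev} identifies $\cQ(\Z/p^2\Z)$ with $\prod_{w\mid p}\cO_w/p^2\cO_w$. Hence the forms counted by $N_M(B)$ avoid a proportion
\[
\omega(p)=1-\Big(1-\frac1p+\frac1{p^2}\Big)^{r(p)}=\frac{r(p)}p+O\Big(\frac1{p^2}\Big)
\]
of the residue classes modulo $p^2$. Put $\omega(p)=0$ for $p\in S$. The large sieve for the moduli $p^2$, as stated in \cite{Se1}, gives
\[
N_M(B)\ll B^{10}\Bigg(\sum_{q\leq B^{1/4}}\mu^2(q)\prod_{p\mid q}\frac{\omega(p)}{1-\omega(p)}\Bigg)^{-1}.
\]
By \eqref{eq:half} the sum is $\gg\sqrt{\log B}$, which completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{AM} M. Artin and D. Mumford, \emph{Some elementary examples of unirational varieties which are not rational}, Proc. London Math. Soc. \textbf{25} (1972), 75--95.

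\bibitem{AS} A. Auel and H. Scheible, \emph{Noether--Lefschetz general complete intersection K3 surfaces over the rationals}, arXiv:2603.03253.

\bibitem{Be} A. Beauville, \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, Lecture Notes in Math. \textbf{1194}, Springer, 1986, 8--18.

\bibitem{BVA} J. Berg and A. V\'arilly-Alvarado, \emph{Odd order obstructions to the Hasse principle on general K3 surfaces}, Math. Comp. \textbf{89} (2020), 1395--1416.

\bibitem{Br} M. Bright, \emph{Brauer groups of diagonal quartic surfaces}, J. Symbolic Comput. \textbf{41} (2006), 544--558.

\bibitem{BBL} M. Bright, T. D. Browning and D. Loughran, \emph{Failures of weak approximation in families}, Compos. Math. \textbf{152} (2016), 1435--1475.

\bibitem{CTS} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{Sur le principe de Hasse et l'approximation faible, et sur une hypoth\`ese de Schinzel}, Acta Arith. \textbf{41} (1982), 33--53.

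\bibitem{CM} D. Coray and C. Manoil, \emph{On large Picard groups and the Hasse principle for curves and K3 surfaces}, Acta Arith. \textbf{76} (1996), 165--189.

\bibitem{CN} P. Corn and M. Nakahara, \emph{Brauer--Manin obstructions on degree 2 K3 surfaces}, arXiv:1710.11116.

\bibitem{Ek} T. Ekedahl, \emph{An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Paul. \textbf{40} (1991), 53--59.

\bibitem{EJ} A.-S. Elsenhans and J. Jahnel, \emph{Cubic surfaces violating the Hasse principle are Zariski dense in the moduli scheme}, Adv. Math. \textbf{280} (2015), 360--378.

\bibitem{HVA} B. Hassett and A. V\'arilly-Alvarado, \emph{Failure of the Hasse principle on general K3 surfaces}, J. Inst. Math. Jussieu \textbf{12} (2013), 853--877.

\bibitem{JS} J. Jahnel and D. Schindler, \emph{Del Pezzo surfaces of degree four violating the Hasse principle are Zariski dense in the moduli scheme}, Ann. Inst. Fourier \textbf{67} (2017), 1783--1807.

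\bibitem{La} S. Lang, \emph{Algebraic number theory}, second edition, Springer, 1994.

\bibitem{vL} R. van Luijk, \emph{K3 surfaces with Picard number one and infinitely many rational points}, Algebra Number Theory \textbf{1} (2007), 1--15.

\bibitem{Se1} J.-P. Serre, \emph{Sp\'ecialisation des \'el\'ements de $\mathrm{Br}_2(\Q(T_1,\ldots,T_n))$}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{311} (1990), 397--402.

\bibitem{Se2} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, third edition, Vieweg, 1997.

\bibitem{SD1} H. P. F. Swinnerton-Dyer, \emph{Two special cubic surfaces}, Mathematika \textbf{9} (1962), 54--56.

\bibitem{SD2} H. P. F. Swinnerton-Dyer, \emph{Arithmetic of diagonal quartic surfaces, II}, Proc. London Math. Soc. \textbf{80} (2000), 513--544.

\bibitem{Te} T. Terasoma, \emph{Complete intersections with middle Picard number 1 defined over $\Q$}, Math. Z. \textbf{189} (1985), 289--296.

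\end{thebibliography}

\end{document}
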